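\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\II}{{\rm II}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\fin}{\hfill //\medskip}
\newcommand{\pt}[1]{\medskip\noindent{\bf #1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{CONCERNING THE MORSE INDEX, TOTAL CURVATURE AND HIGHER BETTI NUMBERS OF MINIMAL HYPERSURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ambrozio, Carlotto and Sharp conjectured that in a closed manifold of positive Ricci curvature the Morse index of an embedded minimal hypersurface controls, linearly, the sum of all its Betti numbers. This is proved here in ambient dimensions $4$ to $7$, over any field and with no bound on the area. It is shown to be false in every ambient dimension from $9$ on, even for bounded area and index. The positive result comes from a linear bound for the total curvature, obtained by coupling neighbouring sheets of the hypersurface.
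\end{abstract}

\section{Introduction and Notations}

{\bf A.} Let $N$ be a closed Riemannian manifold of dimension $n+1$, and let $M\subset N$ be a smooth closed embedded minimal hypersurface. Write $|M|$ for its area, $\nu$ for a local unit normal and $A$ for the second fundamental form. The {\it index} $k$ of $M$ is the index of the second variation of area, which on a field $f\nu$ is
$$Q(f)=\int_M|\nabla f|^2-\big(|A|^2+\Ric(\nu,\nu)\big)f^2 .$$
Schoen, Marques and Neves conjectured that $b_1(M)\le Ck$ when $\Ric>0$. Ambrozio, Carlotto and Sharp \cite{ACS} proposed that the same should hold for the sum of {\it all} the Betti numbers, and this stronger statement is our subject. The method of \cite{Ros,Savo,ACS} turns harmonic forms into variations. It depends on a cancellation which fails in intermediate degrees, see \cite[\S3]{ACS}.

For $n\le6$ Song \cite{Song} proved that $\sum b_i(M)\le C(1+k)$ with $C$ depending on an upper bound for $|M|$, quantifying \cite{CKM,BS}. He conjectured that there are counterexamples for $n\ge7$. For $n=2$ Caniato \cite{Can} has recently bounded the topology by a multiple of $|M|+k$, and he puts forward the control of all Betti numbers by index and volume in higher dimensions as a further problem.

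\pt{B} Betti numbers below are taken over an arbitrary field. Our main result is:

\begin{theorem}\label{T1}
Suppose $3\le n\le6$ and $\Ric>0$. There is a constant $C$, depending only on $N$, such that for every $M$
$$\sum_{i=0}^n b_i(M)+\int_M|A|^n+|M|^{n-1}\le C(1+k).$$
Moreover $M$ has a Morse function with at most $C(1+k)$ critical points.
\end{theorem}

If $M$ is two-sided then $k\ge1$ and $1+k$ can be replaced by $k$. The stable hypersurface $\R P^n\subset\R P^{n+1}$ shows that in general it cannot. Since $k\le C\int(1+|A|^n)$ by \cite{CT}, the quantities $1+k$ and $\int(1+|A|^n)$ are comparable. Without a curvature assumption we have:

\begin{theorem}\label{T2}
Suppose $3\le n\le5$. For any closed $N$ there is a $C$ such that for every $M$
$$\sum_{i=0}^n b_i(M)+\int_M|A|^n\le C\,(|M|+k).$$
\end{theorem}

In high dimensions the conjecture of \cite{ACS} fails, in the way Song expected:

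\begin{theorem}\label{T3}
For each $n\ge8$ there is a closed $(n+1)$-manifold with a $C^\infty$ metric of positive Ricci curvature which contains smooth closed embedded two-sided minimal hypersurfaces $M_j$ of bounded area and bounded index with $b_4(M_j)\to\infty$. For $n=8,9$ it can be taken to be a sphere, with a metric as close as we like to the round one.
\end{theorem}

By the finiteness theorem of Edelen \cite{Ed} there is no such sequence for $n=7$. We do not decide whether the linear bound for the Betti numbers holds in that dimension.

\pt{C} For the basic identities we work with the gradient Brownian system of $M$, from the point of view of Elworthy, Le Jan and Li \cite{ELL}. There the noise at a point is split into a part which moves the point and a redundant part. The covariant derivative of the system sees only the redundant part, the curvature is given by Gauss's equation, and an intrinsic equation involving the Ricci curvature is left when the redundant part is removed. In \S2 this splitting reduces the topology to $\int|A|^n$. In \S3, where Gauss's equation is also used, we study a two point function on neighbouring sheets, and show that the part of $M$ where sheets are very close is controlled by the rest. This takes the place of an area bound.

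The two point function is that of Andrews \cite{And}, and Lemma \ref{point}(i) is a version of inequalities of Brendle \cite{Br}. The additional ingredient is Lemma \ref{point}(ii), where the sign of $|A|^2$ is reversed. The cases $n\le5$ are treated in \S4, the case $n=6$ in \S5, and the counterexamples in \S6. A covering lemma and a barrier computation are in the appendices.

\pt{D} Integrals are over $M$ unless otherwise shown. The constants $C$, $c>0$, and those implied by $O(\cdot)$, do not depend on $M$. We fix $\rho\in\R$ with $\Ric\ge\rho$ and set
$$w=(1+|A|^2)^{1/2}.$$
By Nash's theorem we may suppose $N\subset\R^m$, and $D(p,r)$ denotes a ball of $\R^m$.

An open subset of $M$ is {\it stable} if $Q(f)\ge0$ for all Lipschitz functions $f$ vanishing outside it. Inside a small ball of $N$ the hypersurface $M$ is two-sided. So there is an $r_*\in(0,1)$, depending on $N$, such that at most $k$ unstable sets of diameter $\le2r_*$ can be pairwise disjoint.

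Finally fix a smooth $\psi$, supported in $(-1,1)$, with $\sum_{j\in\mathbb Z}\psi(s-j)^2=1$. The products $\phi_\alpha(x)=\prod_i\psi(x_i/r-\alpha_i)$, $\alpha\in\mathbb Z^m$, form the {\it partition of mesh $r$}.

\section{The gradient system and basic estimates}

{\bf A.} Let $\Pi_x$ be the projection of $\R^m$ onto the normal space of $N$ at $x$. Let $B$ be the second fundamental form of $N$, extended by zero to normal vectors. That of $M$ in $\R^m$ is then $\II=A\nu+B$. The gradient system of $M$ is the orthogonal projection $X(x):\R^m\to T_xM$. The field $X^e=X(\cdot)e$ is the gradient of the height function $\langle e,\cdot\rangle$, and
$$\langle\nabla_vX^e,v'\rangle=\langle\II(v,v'),e\rangle .$$
Thus $\nabla X^e$ vanishes at $x$ if $e\perp\ker X(x)$, which is the defining property of the connection in \cite{ELL}. It gives the following form of the Chern--Lashof inequality \cite{CL}.

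\begin{lemma}\label{morse}
Some height function is a Morse function on $M$ with at most $C\int w^n$ critical points. Hence $\sum b_i(M)\le C\int w^n$.
\end{lemma}

\pf Let $e$ be a standard Gaussian vector. Almost surely $\langle e,\cdot\rangle$ is Morse. The value $X^e(x)$ depends only on the component of $e$ in $T_xM$, and $\nabla X^e(x)$ only on its component in $\ker X(x)$, so they are independent. By the area formula the expected number of zeros of $X^e$ is
$(2\pi)^{-n/2}\int\E|\det\nabla X^e|\le C\int w^n$. \fin

\pt{B} Let $e_i$ be an orthonormal basis of $T_xM$ with $Ae_i=\lambda_ie_i$. Put $\beta_i=B(e_i,\nu)$ and $H=\sum B(e_i,e_i)=\operatorname{trace}\II$. Then $d\nu(e_i)=-\lambda_ie_i+\beta_i$, and Gauss's equation reads
\begin{equation}\label{gauss}
\Ric(\nu,\nu)=\langle H,B(\nu,\nu)\rangle-\sum|\beta_i|^2 .
\end{equation}
The Hessian of $\nu$, as a map into $\R^m$, satisfies for $v\in T_xM$
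\begin{equation}\label{hess}
\begin{gathered}
\langle\nu_{ii},\nu\rangle=-\lambda_i^2-|\beta_i|^2,\qquad \Pi_x\nu_{ii}=O(w),\\
\langle\nu_{ii},v\rangle=-\nabla_iA(e_i,v)-\langle\beta_i,B(e_i,v)\rangle .
\end{gathered}
\end{equation}
By Codazzi's equation $\nabla A$ is within $O(1)$ of a totally symmetric trace free tensor, and
\begin{equation}\label{cod}
\Div A(v)=\sum\langle\beta_i,B(e_i,v)\rangle-\langle H,B(v,\nu)\rangle .
\end{equation}
We also need Simons' identity and the refined Kato inequality, see \cite{SSY}:
\begin{equation}\label{simons}
\Delta A=-|A|^2A+O(w),\qquad |\nabla A|^2\ge\big(1+\tfrac2{n+1}\big)\big|\nabla|A|\big|^2-C .
\end{equation}
Pairing the first with $f^2A$ and integrating gives, for Lipschitz $f$,
\begin{equation}\label{dA}
\int|\nabla A|^2f^2\le C\int(1+|A|^4)f^2+|A|^2|\nabla f|^2 .
\end{equation}
The next lemma is the computation of Schoen, Simon and Yau \cite{SSY}.

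\begin{lemma}\label{ssy}
Let $f=w^q$, where $q=(n-2)/2$ if $3\le n\le5$, and $q=1$ if $n=6$. For Lipschitz $\chi$,
$$\int|\nabla(\chi f)|^2\le0.97\int w^2\chi^2f^2+C\int(|\nabla\chi|^2+\chi^2)f^2 .$$
\end{lemma}

\pf Put $\kappa=2/(n+1)$. By (\ref{simons}), $w\Delta w\ge\kappa|\nabla w|^2-w^4-Cw^2$, and so
$$f\Delta f\ge\frac{q-1+\kappa}{q}|\nabla f|^2-q(w^2+C)f^2 .$$
Multiply by $\chi^2$, integrate and use Young's inequality. This gives the result with any constant greater than $q^2/(2q-1+\kappa)$. For $n=3,4,5,6$ that number is $\frac12,\frac57,\frac{27}{28},\frac79$. \fin

\pt{C} For a constant $\Lambda\ge1$, to be chosen in \S3, define
$$Z(x,y)=\frac{2\langle y-x,\nu(x)\rangle}{|y-x|^2},\qquad
\mu_\pm(x)=\max\Big\{\Lambda,\ \sup_{y\in M\setminus\{x\}}\pm Z(x,y)\Big\},$$
and $\mu=\mu_++\mu_-$. Reversing $\nu$ interchanges $\mu_+$ and $\mu_-$, so $\mu$ is defined on all of $M$. In a chart, with $y=x+s\theta$ and $|\theta|=1$, Taylor's formula shows that $Z$ is smooth in $(x,s,\theta)$ across $s=0$, where it is the normal curvature in the direction $\theta$. So $\mu_\pm$ is locally the supremum of a family bounded in $C^2$. It is therefore Lipschitz, semiconvex, and twice differentiable almost everywhere. Also $\pm\lambda_i\le\mu_\pm$, and since $\sum\lambda_i=0$,
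\begin{equation}\label{Amu}
|A|\le n\mu_\pm,\qquad w\le C\mu .
\end{equation}

\begin{lemma}\label{pack}
For $t\ge1$ the set $\{\mu\le t\}\cap D(p,r)$ has area at most $Cr^n(1+tr)$. In particular $|\{\mu\le t\}|\le Ct$ and
$|M|^{n-1}\le C\big(1+\int\mu^{n-2}\big)$.
\end{lemma}

\pf Increasing $t$, we may suppose $tr\ge1$. Let $\mu(x)\le t$ and $\xi\in\ker X(x)$, with $|\xi|\le c/t$ and $c$ small. As $|\Pi_x(y-x)|\le C|y-x|^2$, we have $2|\langle y-x,\xi\rangle|\le\frac12|y-x|^2$ for all $y\in M$. So $x$ is the unique nearest point of $M$ to $x+\xi$. On such pairs the map $(x,\xi)\mapsto x+\xi$ is thus injective, and its Jacobian is at least $2^{-n}$. For $x\in D(p,r)$ its image lies in $D(p,2r)$ and within $c/t$ of $N$, so has volume at most $Cr^{n+1}t^{n+1-m}$. Division by the volume $c\,t^{n-m}$ of a fibre gives the first claim. For the last, note that if $|M|\ge2C$ then $\mu>|M|/2C$ on at least half of $M$. \fin

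\section{The two point estimate}

{\bf A.} Write $\Theta=\nabla\log\mu$ and, for $\epsilon>0$, let $T=\{|A|\ge\epsilon\mu\}$. On $T$ the distance to other sheets is at least a fixed fraction of the radius of curvature.

\begin{proposition}\label{main}
Given $\eta>0$ there are $\Lambda$, $\epsilon$ and $C_\eta$, independent of $M$, such that for all Lipschitz $g$
\begin{multline*}
\int\big(|A|^2+\rho+|\Theta|^2\big)g^2+\langle\Theta,\nabla g^2\rangle\\
\le2\int_T|A|^2g^2+\eta\int\big(|\nabla g|^2+(w^2+|\Theta|^2)g^2\big)+C_\eta\int\frac{g^2}{\mu}.
\end{multline*}
\end{proposition}

Let $\delta>0$ be small and $\Lambda\ge1/\delta$. In \S3A--C the constants depend only on $N$. Put $u=\mu_+$, $P=u-A\ge0$, and
$$\Gamma=\sum_i\frac{u_i^2}{(1+\delta)u-\lambda_i}\ \ge\ c\,\frac{|\nabla u|^2}{u}.$$

\begin{lemma}\label{point}
Suppose $u(x)>\Lambda$ and $u$ is twice differentiable at $x$. Then at $x$:

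(i) $\Delta u\ge2\Gamma-|A|^2u-Cu$;

(ii) if $|A|\le\delta u$,
$$\Delta u+\frac4u\langle A,\nabla^2u\rangle\ge2\Gamma+(|A|^2+\rho)u-C\delta\Big(\Gamma+w^2u+\frac{|\nabla A|^2}{u}\Big).$$
\end{lemma}

\pf We shall find $\tau\in T_xM$ with
\begin{equation}\label{tau}
\nabla u=P\tau+O(1),\qquad \Delta u\ge2\langle P\tau,\tau\rangle-|A|^2u-Cu .
\end{equation}
By Cauchy--Schwarz the first of these implies
\begin{equation}\label{Gam}
\Gamma\le\langle P\tau,\tau\rangle+C/(\delta u)\le\langle P\tau,\tau\rangle+C\delta u,
\end{equation}
and (i) follows.

Suppose first that $Pe=0$ for a unit vector $e$, which cannot happen in (ii). Since $P\ge0$ near $x$, each $\nabla_vP$ vanishes on $\ker P\times\ker P$. So $u_v=\nabla_vA(e,e)$, and $(\nabla_eP)e=-P\tau$ for some $\tau$. The smooth function $s\mapsto Z(x,\exp_xse)$ is maximal at $0$, where its derivative is $\frac13\nabla_eA(e,e)+O(1)$. Hence $u_e=O(1)$, and by Codazzi's equation
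$$\langle P\tau,v\rangle=\nabla_eA(e,v)-u_e\langle e,v\rangle=u_v+O(1),\qquad |v|=1 .$$
Extend $e$ to a field $V$ with $\nabla_vV=\langle v,e\rangle\tau$ at $x$. Then $\langle PV,V\rangle$ has a minimum at $x$, so
$$0\le\Delta u-\Delta A(e,e)+4\nabla_eP(e,\tau)+2\langle P\tau,\tau\rangle .$$
With (\ref{simons}) this gives (\ref{tau}).

\pt{B} Otherwise $u(x)=Z(x,y)$ for some $y\ne x$. Put $z=y-x$, $z^\top=X(x)z$ and $z_i=\langle z,e_i\rangle$, and let $R$ be the reflection of $\R^m$ in $z^\perp$. We have $\langle z,\nu\rangle=\frac u2|z|^2$, so $|z|\le2/u$ and $R\nu=\nu-uz$. The function
$$F=\tfrac12u(x)|y-x|^2-\langle y-x,\nu(x)\rangle\ge0$$
of two variables vanishes at our pair of points. Its first derivatives therefore vanish there:
\begin{equation}\label{first}
R\nu\perp T_yM,\qquad \tfrac12|z|^2u_i=(u-\lambda_i)z_i+\langle z,\beta_i\rangle .
\end{equation}
Its second derivatives along $e_i$ and $v\in T_yM$ are, using (\ref{first}) for the last,
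\begin{align*}
F_{ii}&=\tfrac12|z|^2u_{ii}-2u_iz_i+u-\lambda_i-\langle z,u\II_{ii}+\nu_{ii}\rangle,\\
F_{vv}&=u|v|^2-\langle R\nu,\II_y(v,v)\rangle,\qquad
F_{iv}=-\langle(u-\lambda_i)e_i+\beta_i,Rv\rangle .
\end{align*}

We now couple the two points. Move $x$ in the direction $e_i$ and $y$ in the reflected direction $Re_i$. Taylor's formula on $N$ gives, for a unit vector $\xi\in T_xN$,
$$\Pi_xz=\tfrac12B(z,z)+O(|z|^3)=-\Pi_yz+O(|z|^3),\qquad \Pi_y\xi=-B(z,\xi)+O(|z|^2).$$
Consequently
\begin{equation}\label{Rnu}
\Pi_yR\nu=-B(z,\nu)+\tfrac u2B(z,z)+O(|z|^2),
\end{equation}
and $\Pi_yRe_i=-B(z,e_i)+z_i|z|^{-2}B(z,z)+O(|z|^2)$. Both are $O(|z|)$. By (\ref{first}), $R\nu=\pm\nu(y)+\Pi_yR\nu+O(|z|^2)$, and as $Re_i\perp R\nu$ we get $\langle Re_i,\nu(y)\rangle=O(|z|^2)$. The vectors $X(y)Re_i$ are orthonormal up to $O(|z|^2)$. Let $e_i'$ be the orthonormal basis of $T_yM$ obtained from them by the Gram--Schmidt process. Then $Re_i'=e_i+\omega_i$, where
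\begin{equation}\label{om}
\omega_i=B(z,e_i)-\frac{z_i}{|z|^2}B(z,z)+O(|z|^2),\qquad \langle e_i,\omega_i\rangle=-\tfrac12|\omega_i|^2 .
\end{equation}
Evaluate the Hessian of $F$ on $(\alpha_ie_i,e_i')$, for numbers $\alpha_i$, and sum. Since $nu=\sum(u-\lambda_i)$, we obtain
\begin{equation}\label{key}
\begin{split}
\tfrac12|z|^2\sum\alpha_i^2u_{ii}\ge{}&\sum\alpha_i^2\big(2u_iz_i+\langle z,u\II_{ii}+\nu_{ii}\rangle\big)+\langle R\nu,H(y)\rangle\\
&-\sum(u-\lambda_i)\big((\alpha_i-1)^2+\alpha_i|\omega_i|^2\big)+2\sum\alpha_i\langle\beta_i,\omega_i\rangle .
\end{split}
\end{equation}

Let $\tau=2z^\top/|z|^2$. Then (\ref{first}) gives the first part of (\ref{tau}). For the second take $\alpha_i=1$ and set
$$I_1=\frac{\langle B(z^\top,\nu),B(z,z)\rangle}{|z|^2},\quad I_2=\sum\langle\beta_i,B(e_i,z^\top)\rangle,\quad I_3=\langle H,B(z^\top,\nu)\rangle .$$
Note that $z=z^\top+O(u|z|^2)$. Also $\pm\nu(y)=\nu+O(u|z|)$, whence $H(y)=H+O(u|z|)$. By (\ref{hess}), (\ref{cod}) and (\ref{first})--(\ref{om}) we have, modulo $O(u|z|^2)$,
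\begin{gather*}
2\sum u_iz_i=|z|^2\langle P\tau,\tau\rangle+2I_1,\qquad
\sum\langle z,\nu_{ii}\rangle=-\tfrac u2|z|^2|A|^2+I_3-2I_2,\\
\langle R\nu,H(y)\rangle=-I_3,\qquad 2\sum\langle\beta_i,\omega_i\rangle=2I_2-2I_1 .
\end{gather*}
The other terms on the right of (\ref{key}) are $O(u|z|^2)$. The $I$'s cancel, which proves (\ref{tau}).

For (ii) take $\alpha_i=(1+4\lambda_i/u)^{1/2}$. Let $s=|z^\top|/|z|$ and $\mathcal R=us^2+w^2/u$. Since $u\ge1/\delta$ and $w\le2\delta u$, each of
$$sw/u,\qquad w/u^2,\qquad s^2w^2/u,\qquad |A|^3/u^2$$
is $O(\delta\mathcal R)$. Splitting $z$ into its three orthogonal components gives
\begin{equation}\label{pyth}
1=s^2+\tfrac14u^2|z|^2+O(|z|^2).
\end{equation}
So $u\langle z,\nu\rangle=2+O(s^2+u^{-2})$. Up to errors $O(s/u+u^{-2})$ we now have $z=2\nu/u$, $\omega_i=2\beta_i/u$ and, by (\ref{Rnu}), $\Pi_yR\nu=0$. Hence modulo $O(\delta\mathcal R)$ the two terms of (\ref{key}) containing $\omega_i$ cancel, the term in $H(y)$ vanishes, and
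\begin{align*}
2\sum\alpha_i^2u_iz_i&=4us^2,\\
\sum(u-\lambda_i)(\alpha_i-1)^2&=\tfrac4u|A|^2,\\
\sum\alpha_i^2\langle z,u\II_{ii}\rangle&=\tfrac8u|A|^2+\tfrac2u\langle H,B(\nu,\nu)\rangle,\\
\sum\alpha_i^2\langle z,\nu_{ii}\rangle&=-\tfrac2u\Big(|A|^2+\sum|\beta_i|^2\Big)+O(\delta|z^\top||\nabla A|).
\end{align*}
By Gauss's equation (\ref{gauss}) the embedding drops out of the sum:
$$\tfrac12|z|^2\sum\alpha_i^2u_{ii}\ge4us^2+\tfrac2u\big(|A|^2+\Ric(\nu,\nu)\big)-C\delta\big(\mathcal R+|z^\top||\nabla A|\big).$$
Multiply by $2/|z|^2$, which by (\ref{pyth}) is $\frac12(u^2+|\tau|^2)+O(1)$. Using $|\tau|=2s/|z|$ and $w\le2\delta u$ we get
$$\sum\alpha_i^2u_{ii}\ge(2-C\delta)u|\tau|^2+(|A|^2+\rho)u-C\delta\big(w^2u+u^{-1}|\nabla A|^2\big).$$
Finally $\Gamma\le(1+\delta)u|\tau|^2+C\delta u$ by (\ref{Gam}), and (ii) follows. \fin

\pt{C} {\it Proof of Proposition \ref{main}.} Let $\delta_1=\delta e^{-1/\delta}$, $\Lambda=\delta_1^{-2}$ and $\epsilon=\delta\delta_1$. Let $\zeta$ be the continuous function of $t=|A|/u$ which is $1$ for $t\le\delta_1$, is $0$ for $t\ge\delta$, and is linear in $\log t$ in between. Thus $|t\zeta'|\le\delta$. The tensor $a=1+4\zeta A/u$ is Lipschitz and positive, and by (\ref{cod})
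$$|\Div a|\le Cu^{-1}(1+\delta|\nabla u|+\delta|\nabla A|).$$
So $|\langle\Div a,\nabla u\rangle|$ is bounded by a multiple of the error term in (ii).

Add $\zeta$ times (ii) to $1-\zeta$ times (i), noting that $|A|\ge1/\delta$ where $\zeta<1$. Where $u=\Lambda$ we have $|A|\le n\Lambda$, and almost everywhere on that set $\nabla u=0$ and $\nabla^2u\ge0$. The singular part of the Hessian of a semiconvex function is non-negative. Hence, as distributions,
\begin{multline*}
\Div(a\nabla u)\ge2\Gamma+(|A|^2+\rho)u-2(1-\zeta)|A|^2u\\
-C\delta\big(\Gamma+w^2u+u^{-1}|\nabla A|^2\big)-C\Lambda^3 .
\end{multline*}

Add to this the corresponding inequality for $\mu_-$. The sum does not depend on the choice of $\nu$. Let $G=(\Gamma_++\Gamma_-)/\mu$. Corresponding denominators in $\Gamma_+$ and $\Gamma_-$ add up to $(1+\delta)\mu$, so by Cauchy--Schwarz
$$G\ge|\Theta|^2/(1+\delta).$$
Also $\sum a_\pm\nabla\mu_\pm=\mu\big(\Theta+O(\delta G^{1/2})\big)$, and outside $T$ we have $(1-\zeta_\pm)\mu_\pm\le|A|/\delta_1\le\delta\mu$. Testing against $g^2/\mu$ therefore gives
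\begin{multline*}
\int\big(2G-|\Theta|^2+|A|^2+\rho\big)g^2+\langle\Theta,\nabla g^2\rangle\le2\int_T|A|^2g^2+C\Lambda^3\int\frac{g^2}\mu\\
+C\delta\int\Big(|\nabla g|^2+(G+w^2)g^2+\frac{|\nabla A|^2g^2}{\mu_+\mu_-}\Big).
\end{multline*}
By (\ref{Amu}), $|A|^2/(\mu_+\mu_-)\le C\mu_\pm/\mu$. So (\ref{dA}) with $f=g(\mu_+\mu_-)^{-1/2}$ shows that
$$\int\frac{|\nabla A|^2g^2}{\mu_+\mu_-}\le C\int|\nabla g|^2+(G+w^2)g^2 .$$
Since $(2-C\delta)G-|\Theta|^2\ge(1-C'\delta)|\Theta|^2$, it remains only to take $\delta$ small. \fin

\pt{D} The proposition will be used in two forms.

\begin{corollary}\label{cor}
(i) With $\eta=10^{-3}$, for all Lipschitz $g$,
$$\int w^2g^2\le1.01\int|\nabla g|^2+3\int_Tw^2g^2+C\int g^2 .$$
(ii) Let $3\le n\le6$, $g=\mu^{(n-2)/2}$ and $E=\int|\nabla g|^2+w^2g^2$. Then
$$\tfrac54\int|\nabla g|^2+\int(|A|^2+\rho)g^2\le2\int_T|A|^2g^2+6\eta E+C_\eta .$$
\end{corollary}

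\pf For (i) use $|\langle\Theta,\nabla g^2\rangle|\le(1-\eta)|\Theta|^2g^2+(1-\eta)^{-1}|\nabla g|^2$. In (ii) we have $|\Theta|^2g^2\le4|\nabla g|^2$ and
$$|\Theta|^2g^2+\langle\Theta,\nabla g^2\rangle=\frac{4(n-1)}{(n-2)^2}|\nabla g|^2\ge\tfrac54|\nabla g|^2 .$$
The term $C_\eta g^2/\mu$ is at most $\eta g^2$ except on $\{\mu\le C_\eta/\eta\}$, over which its integral is bounded by Lemma \ref{pack}. \fin

\section{Hypersurfaces of dimension three, four and five}

{\bf A.} {\it Proof of Theorem \ref{T2}.} Let $f=w^{(n-2)/2}$. Lemma \ref{ssy} with $\chi=1$, Corollary \ref{cor}(i) with $g=f$, and Young's inequality give
\begin{equation}\label{thick}
\int|\nabla f|^2\le C\int w^n,\qquad \int w^n\le C\int_Tw^n+C|M| .
\end{equation}

Take $L$ large. For $j\ge0$ let $\{\phi_{j\alpha}\}$ be the partition of mesh $Le^{-L(j-1)}$, and set
$$\chi_{j\alpha}=\psi(L^{-1}\log w-j)\,\phi_{j\alpha}.$$
Then $\sum\chi_{j\alpha}^2=1$ and $\sum|\nabla\chi_{j\alpha}|^2\le CL^{-2}(|\nabla\log w|^2+w^2)$. If $Q(\chi f)\ge0$, Lemma \ref{ssy} gives $\int w^n\chi^2\le C\int(|\nabla\chi|^2+\chi^2)f^2$. So the $\chi_{j\alpha}$ with this property contribute to $\int_Tw^n$ at most
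$$CL^{-2}\int w^n+C\int w^{n-2},$$
with $C$ independent of $L$.

Consider the others. For $j$ up to some $j_0(L)$ the function $w$ is bounded on their supports, and they contribute at most $C_L|M|$. For $j>j_0(L)$ the sets $\{\chi_{j\alpha}\ne0\}$ are unstable and have diameter at most $r_*$. Each meets at most $C_L$ of the rest, so there are at most $C_Lk$ of them. On the intersection of such a set with $T$ we have $\epsilon\mu\le w\le e^{L(j+1)}$. Hence $\int_Tw^n\chi_{j\alpha}^2\le C_L$ by Lemma \ref{pack}.

Substituting in (\ref{thick}),
$$\int w^n\le CL^{-2}\int w^n+C\int w^{n-2}+C_L(|M|+k).$$
For large $L$, Young's inequality gives $\int w^n\le C(|M|+k)$. Now apply Lemma \ref{morse}. \fin

\pt{B} {\it Proof of Theorem \ref{T1} for $n\le5$.} Take $\rho>0$, and $\eta$ small compared with $\min(1,\rho)$. By Lemma \ref{pack}, Corollary \ref{cor}(ii) and Theorem \ref{T2},
$$|M|^{n-1}\le C(1+E)\le C\Big(1+\int_T|A|^n\Big)\le C(1+|M|+k).$$
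As $n\ge3$ this gives $|M|^{n-1}\le C(1+k)$. So $\int w^n\le C(1+k)$, and Lemma \ref{morse} completes the proof. \fin

\section{Hypersurfaces of dimension six}

{\bf A.} Let $n=6$ and $\rho>0$. Lemma \ref{ssy} is not available for $q=2$, and we use $g=\mu^2$ instead of $w^2$. This function need not decay along flat parallel sheets, so it cannot be cut off as in \S4. We shall split it into high and low frequencies. The index enters through the following lemma, proved in Appendix I. For related decompositions into balls and annuli see \cite{GNY,Song}.

\begin{lemma}\label{cover}
There are at most $C(1+k)$ balls $D_i=D(p_i,r_i)$, whose radii $r_i\le1$ are powers of $2$, with the following properties. No point lies in more than $C$ balls of the same radius. The function $W=\sum r_i^{-2}1_{D_i}$ is at least $1$ on $M$, and for all Lipschitz $f$
$$\int w^2f^2\le\int|\nabla f|^2+CWf^2 .$$
\end{lemma}

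\begin{proposition}\label{six}
With $g=\mu^2$, and $T$, $E$ as in Corollary \ref{cor}(ii) for a given $\eta\in(0,1)$,
$$\int_T|A|^2g^2\le\int|\nabla g|^2+5\eta E+C_\eta(1+k).$$
\end{proposition}

\noindent{\it Proof of Theorem \ref{T1} for $n=6$.} In Corollary \ref{cor}(ii) write $2=\frac98+\frac78$. Apply the proposition to the first part and absorb the second on the left. This gives
$$\min(\tfrac18,\rho)\,E\le12\eta E+C_\eta(1+k).$$
For small $\eta$ we get $\int w^2\mu^4\le E\le C(1+k)$. The theorem follows from (\ref{Amu}) and Lemmas \ref{pack} and \ref{morse}. \fin

\pt{B} {\it Proof of Proposition \ref{six}.} Let $g_j=g\,\psi(L^{-1}\log\mu-j)$. Fix $L$ so large that $\sum|\nabla g_j|^2\le(1+\eta)|\nabla g|^2$. Then $\sum g_j^2=g^2$, and the numbers $E_j=\int|\nabla g_j|^2+w^2g_j^2$ have sum at most $2E$. From now on constants may depend on $\eta$, and so on $L$ and $\epsilon$. With $\lambda=e^{Lj}$ we have $\lambda/C\le\mu\le C\lambda$ where $g_j\ne0$. We may take $\psi\ge0$, so that $0\le g_j\le C\lambda^2$.

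For a small $\sigma>0$ write $g_j=h+v$, where
$$\sigma^2\lambda^2v-\Delta v=\sigma^2\lambda^2g_j .$$
By the maximum principle $0\le v\le C\lambda^2$. Since $\Delta v=-\sigma^2\lambda^2h$,
\begin{equation}\label{split}
\int|\nabla g_j|^2=\int|\nabla h|^2+|\nabla v|^2+2\sigma^2\lambda^2h^2 .
\end{equation}
Let $W_j$ be the part of $W$ which comes from the balls with $\lambda r_i\le\sigma^{-2}$. The rest of $W$ is at most $C\sigma^4\lambda^2$. So for small $\sigma$ Lemma \ref{cover} gives
\begin{equation}\label{stab}
\int w^2f^2\le\int|\nabla f|^2+Uf^2,\qquad U=\sigma^2\lambda^2+CW_j\ge1 .
\end{equation}
Set
$$\mathcal R_j=\int W_j\big(g_j^2+v^2+\lambda^{-2}|\nabla v|^2+\lambda^{-2}w^2v^2\big).$$

We use (\ref{stab}) three times, with constants independent of $\sigma$. First, $f=h$ and (\ref{split}) give
$$\int w^2h^2\le\int|\nabla g_j|^2+C\mathcal R_j,\qquad\text{whence}\qquad\int w^2v^2\le C(E_j+\mathcal R_j).$$
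Next, the Ricci curvature of $M$ is at least $-\frac56|A|^2-C$. By Bochner's formula,
$\int|\nabla^2v|^2\le\int(\Delta v)^2+(\frac56w^2+C)|\nabla v|^2$. So $f=|\nabla v|$ and (\ref{split}) give
$$\int w^2|\nabla v|^2\le C\int(\Delta v)^2+U|\nabla v|^2\le C\lambda^2(\sigma^2E_j+\mathcal R_j).$$
Finally, $f=wv$ and Lemma \ref{ssy} give
$$\int w^4v^2\le C\int w^2|\nabla v|^2+Uw^2v^2\le C\lambda^2(\sigma^2E_j+\mathcal R_j).$$

On $T\cap\{g_j\ne0\}$ we have $w\ge\lambda/C$. As $g_j^2\le(1+\eta)h^2+Cv^2$, the first and last estimates yield
$$\int_Tw^2g_j^2\le(1+\eta)\int|\nabla g_j|^2+C\sigma^2E_j+C\mathcal R_j .$$
Fix $\sigma$ with $2C\sigma^2\le\eta$, and let constants now depend on it too. By Lemma \ref{pack}, the $j$ below any fixed $j_0$ contribute only a constant to $\int_Tw^2g^2$. It is therefore enough to show that, for a suitable $j_0$ and all $K\ge1$,
\begin{equation}\label{err}
\sum_{j\ge j_0}\mathcal R_j\le CK^3(1+k)+CK^{-4}E,
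\end{equation}
since we may then sum over $j$ and take $K$ large.

\pt{C} Let $D=D(p,r)$ with $\lambda r\le2\sigma^{-2}$. Put
$$\varrho=(r^2+|x-p|^2)^{1/2},\qquad a=\sigma\lambda/2,\qquad\Phi=\varrho^{-3}e^{-a\varrho}.$$
On $M$ we have $|\nabla\varrho|\le1$ and $\Delta\varrho\ge5/\varrho-C$, so
$$\frac{\Delta\Phi}{\Phi}\le-\frac3{\varrho^2}+\frac a\varrho+a^2+C\Big(\frac3\varrho+a\Big)\le-\frac1{\varrho^2}+2a^2+C' .$$
For $j\ge j_0$, with $j_0$ large, it follows that $(\sigma^2\lambda^2-\Delta)\Phi\ge cr^{-5}1_D$. Lemma \ref{pack}, applied on dyadic shells about $p$, gives $\int_{\{g_j\ne0\}}\Phi\le C\lambda^{-3}$. Hence
$$cr^{-5}\int_Dv\le\sigma^2\lambda^2\int g_j\Phi\le C\lambda .$$
With $v\le C\lambda^2$, and Lemma \ref{pack} again for $g_j$, this shows that
$$\int_D(g_j^2+v^2)\le C\lambda^3r^5 .$$

Apply this to $D(p_i,2r_i)$, for a ball occurring in $W_j$. Testing $-\Delta v\le\sigma^2\lambda^2g_j$ against $v$ times the square of a cut-off function gives $\int_{D_i}|\nabla v|^2\le C\lambda^3r_i^3$. So $D_i$ contributes to $\mathcal R_j$ at most
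$$C(\lambda r_i)^3+C\lambda r_i+C(\lambda r_i)^2r_i^{-4}\int_{D_i}w^2 .$$
Summing the geometric series in $j$,
$$\sum_{j\ge j_0}\mathcal R_j\le C(1+k)+C\sum_ir_i^{-4}\int_{D_i}w^2 .$$
By (\ref{Amu}) and Lemma \ref{pack}, the part of $D_i$ where $\mu\le K/r_i$ contributes at most $CK^3$ to the last sum. The remaining parts contribute at most $CK^{-4}E$ in all, because
$\sum_{r_i>K/\mu}r_i^{-4}1_{D_i}\le CK^{-4}\mu^4$. This proves (\ref{err}). \fin

\section{Counterexamples in high dimensions}

{\bf A.} We start from a minimal hypersurface which is singular along a circle, and smooth it towards its two sides alternately. The picture comes from the smoothings of Hardt and Simon \cite{HS} and the graph of Bombieri, De Giorgi and Giusti \cite{BDG}. For other constructions near cylindrical cones see \cite{Simon,Sz}.

We use the standard theory of perimeter minimizers \cite{Giusti}, and Ilmanen's maximum principle \cite{Ilm}: {\it if the supports of two stationary integral $n$-varifolds in an $(n+1)$-manifold meet in a set of zero $\mathcal H^{n-2}$ measure, then they are disjoint.}

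Let $n=8$ or $9$. Write a point of $S^{n+1}\subset\R^4\times\R^{n-4}\times\mathbb C$ as $(\xi,\xi',e^{i\phi}\cos r)$, with $|\xi|=\sin r\cos\theta$ and $|\xi'|=\sin r\sin\theta$. The round metric is
$$dr^2+\sin^2r\,g_{S^{n-1}}+\cos^2r\,d\phi^2 .$$
Define $\theta_0$ by $\cos2\theta_0=c_0=(8-n)/(n-2)$. The closure $\Sigma$ of $\{\theta=\theta_0\}$ is stationary, and is smooth away from the {\it axis} $\{r=0\}$. On functions of $(r,\phi)$ its Jacobi operator is
$$J=\partial_r^2+\big((n-2)\cot r-\tan r\big)\partial_r+\frac{\partial_\phi^2}{\cos^2r}+\frac{n-2}{\sin^2r}+n .$$
Thus $Jr^{-a}=\big(a^2-(n-3)a+n-2+O(r^2)\big)r^{-a-2}$. The roots of the quadratic are $2,3$ if $n=8$, and $3\pm\sqrt2$ if $n=9$. Set
$$y=(\theta_0-\theta)\sin r,\qquad\gamma=\cos2\theta-c_0,\qquad\Psi=r^{7/2}\gamma .$$
To first order $y$ is the height above $\Sigma$, and $\Psi/(r^{5/2}y)$ lies between positive constants.

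Let $\mathcal M(G)$ denote the trace of $\nabla^2G$ on $(\nabla G)^\perp$. If $\nabla G\ne0$, then $\mathcal M(G)\ge0$ at a local minimum of $G$ on a smooth minimal hypersurface. The following is proved in Appendix II.

\begin{lemma}\label{bar}
There are $r_0,\kappa,a_0>0$ and an even $K\ge4$ such that on $\{0<r\le r_0\}$:

(i) $\nabla\Psi\neq0$ and $\mathcal M(\Psi)=b\Psi/r^2$, where $c\le b\le C$;

(ii) for $0<a<a_0$ and $|\phi-\phi_0|\le1$, the functions
$$G=\pm\Psi-ar^K+a\kappa^K(\phi-\phi_0)^K$$
satisfy $\nabla G\ne0$ and $\mathcal M(G)<0$ wherever $G<0$.
\end{lemma}

Fix $r_0$ so small that, in addition, $\{r\le r_0\}$ is strictly mean convex, and $Jr^{-5/2}<0$, $Jr^{-11/4}<0$ there.

\pt{B} {\it The minimizers.} Fix an integer $l\ge2$. In \S6B--C constants may depend on $l$. There is a solution $\varphi(r)\cos l\phi$ of the Jacobi equation with $\varphi\sim r^{-a}$ at $0$, where $a\in(1,2]$ is the smaller root. The function $r^{5/2}\varphi$ tends to $0$ at $0$ and, as $Jr^{-5/2}<0$, has no positive local maximum. So $\varphi>0$ on $(0,r_0]$.

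For small $\varepsilon>0$ minimize perimeter among subsets of $\{r<2r_0\}$ which agree with $\{y<\varepsilon\varphi(r_0)\cos l\phi\}$ on $\{r\ge r_0\}$. Unions of minimizers are minimizers, so there is a largest one, $\Omega$. Let $M_\varepsilon=\partial\Omega\cap\{r<r_0\}$. By mean convexity its closure meets $\{r=r_0\}$ only in the prescribed boundary.

The set $\Omega$ is invariant under $SO(4)\times SO(n-4)$ and under $\phi\mapsto\phi+2\pi/l$. Apply Steiner symmetrization about $0$ in the variable $\phi$ modulo $2\pi/l$. This preserves the exterior data and the volume, and does not increase the perimeter, so it leaves $\Omega$ unchanged. Thus $\Omega$ is even in $\phi$ and decreases for $0<\phi<\pi/l$.

The singular set of $M_\varepsilon$ is invariant and has dimension at most $n-7\le2$, while orbits off the axis have dimension at least $3$. So $M_\varepsilon$ is smooth off the axis. By Lemma \ref{bar}(i), $\Psi$ has no positive maximum or negative minimum on it, and hence
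\begin{equation}\label{apriori}
|\Psi|\le C\varepsilon\quad\text{on }M_\varepsilon .
\end{equation}
Therefore, as $\varepsilon\to0$, $M_\varepsilon$ converges to $\Sigma$ smoothly and with multiplicity one on compact subsets of $\{0<r<r_0\}$.

\begin{lemma}\label{sign}
If $r_1$ is small, and then $\varepsilon$ is small, $(-1)^j\Psi>0$ on
$M_\varepsilon\cap\{r\le r_1,\ |\phi-j\pi/l|<\pi/6l\}$ for every integer $j$.
\end{lemma}

\pf Let $r_2>0$ be small, and consider $r^{11/4}(y/\varepsilon-\varphi\cos l\phi)$ on $M_\varepsilon\cap\{r\ge r_2\}$. It vanishes at $r=r_0$. By (\ref{apriori}) it is bounded independently of $\varepsilon$, and is at most $Cr_2^{1/4}$ at $r=r_2$. If it had a larger maximum $t$, then $M_\varepsilon$ would touch the graph
$$y=\varepsilon(\varphi\cos l\phi+tr^{-11/4})$$
from below. The minimal surface operator of this graph is $\varepsilon tJr^{-11/4}+O(\varepsilon^2)$. This is negative for small $\varepsilon$, so such a contact is impossible. The minimum is treated in the same way. Letting $r_2\to0$ we see that $y/\varepsilon-\varphi\cos l\phi\to0$ on $M_\varepsilon$, uniformly away from the axis.

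Take $j=0$ and $|\phi_0|<\pi/6l$. For small $r_1$, and then small $\varepsilon$, we have $\Psi\ge c\varepsilon r_1^{5/2}$ at the points of $M_\varepsilon$ with $r=r_1$ and $|\phi|\le\pi/3l$. Let $G$ be as in Lemma \ref{bar}(ii), with the plus sign and $a=c\varepsilon r_1^{5/2-K}$. Consider it on
$$M_\varepsilon\cap\{r\le r_1,\ |\phi-\phi_0|\le\pi/6l\}.$$
It is non-negative on the axis and where $r=r_1$. Where $|\phi-\phi_0|=\pi/6l$, (\ref{apriori}) gives
$$G\ge\varepsilon\big(cr_1^{5/2-K}(\kappa\pi/6l)^K-C\big),$$
which is positive for small $r_1$. By Lemma \ref{bar}(ii) there is no negative minimum elsewhere, so $G\ge0$.

Taking $\phi=\phi_0$ shows that $\Psi\ge ar^K$ on the set in the statement. There $M_\varepsilon$ can meet $\Sigma$ only on the axis, and so by Ilmanen's principle not at all. Other values of $j$ are alike. \fin

\begin{lemma}
$M_\varepsilon$ is smooth.
\end{lemma}

\pf By symmetry and Lemma \ref{sign} we need only consider the sector $\{r<r_1,\ 0<\phi<\pi/l\}$. With $\nu$ pointing out of $\Omega$, the function $f_0=\langle\partial_\phi,\nu\rangle$ is a non-negative Jacobi field there, off the axis. If it vanished on a component, that component would be a union of $\phi$-arcs crossing the sector. This contradicts Lemma \ref{sign}, since $\Psi$ is constant on such arcs. So $f_0>0$, and each arc off the axis meets $M_\varepsilon$ at most once. Ilmanen's principle, applied to $M_\varepsilon$ and its rotations in $\phi$, shows that the axis too contains at most one point $p$ of $M_\varepsilon$ in the sector.

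Take a small ball $D$ about $p$ and any Killing field $V$ of the sphere. For large $C$ the bounded function $f=(\langle V,\nu\rangle-Cf_0)_+$ on $M_\varepsilon\cap D\setminus\{p\}$ vanishes near $\partial D$. If $\chi$ cuts off a neighbourhood of $p$, then $Q(\chi f)=\int f^2|\nabla\chi|^2$, which can be made arbitrarily small. As $Q\ge0$ on $M_\varepsilon$, the Cauchy--Schwarz inequality for $Q$ shows that $f$ is a Jacobi field. Every component reaches $\partial D$, by the maximum principle for the distance from $p$. So $f=0$.

Since Killing fields span the tangent space at $p$, it follows that $f_0\ge c>0$ near $p$. Hence $\partial\Omega$ is a Lipschitz graph there, and being minimizing it is smooth. \fin

\pt{C} {\it Closing up.} Given $s<r_0/4$, take $r_1<s/4$. On $\{s/2\le r\le s\}$ multiply the function whose graph over $\Sigma$ is $M_\varepsilon$ by a fixed cut-off. This gives a smooth closed embedded hypersurface $M'$, equal to $M_\varepsilon$ for $r\le s/2$ and to $\Sigma$ for $r\ge s$. Its mean curvature is supported in $\{s/2\le r\le s\}$ and tends to $0$ in $C^\infty$ with $\varepsilon$.

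Multiplying the metric by $e^{2\omega}$, with $\omega=0$ on $M'$, changes the mean curvature by $n\partial_\nu\omega$. So we can make $M'$ minimal with an $\omega$ which is supported in $\{s/3<r<2s\}$ and tends to $0$ in $C^\infty$.

\begin{proposition}\label{block}
There is an $I$, independent of $l$ and $s$, such that along a sequence $\varepsilon\to0$ the area and index of $M'$ are at most $I$, the eigenvalues of its second variation are at least $-I$, and $b_4(M')\ge l-1$.
\end{proposition}

\pf The area is bounded by comparison with $\Sigma$.

Being stable, $M_\varepsilon$ carries a positive Jacobi field $h_\varepsilon$ \cite{FS}. By Harnack's inequality we may normalize these so that, along a sequence, they converge smoothly on compact sets to a positive Jacobi field $h$ on $\Sigma\cap\{0<r<r_0\}$. For any positive Jacobi field $h$ on a compact domain $D$ with outer conormal $\mathbf n$, the part of $Q(f)$ coming from $D$ is
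\begin{equation}\label{gs}
\int_Dh^2|\nabla(f/h)|^2+\int_{\partial D}f^2\,\partial_{\mathbf n}\log h .
\end{equation}
Use this with $h_\varepsilon$ on $M'\cap\{r\le s/4\}$. It bounds the second variation of $M'$ below by a Robin form on $M'\cap\{r\ge s/4\}$. These forms, and their eigenvalues, converge to those of a Robin form $Q_0$ on $\Sigma\cap\{r\ge s/4\}$.

Now use (\ref{gs}) with $h$ on $\{s/4\le r\le r_0/2\}$. The boundary terms at $r=s/4$ cancel. At $r=r_0/2$ Harnack's inequality bounds $|\nabla\log h|$ independently of $l$ and $s$. So
$$Q_0(f)\ge\int_{\{s/4\le r\le r_0/2\}}h^2|\nabla(f/h)|^2+Q_1(f),$$
where $Q_1$ is a fixed Robin form on $\Sigma\cap\{r\ge r_0/2\}$. A space on which $Q_0\le0$ restricts injectively to one on which $Q_1\le0$. Hence the number of non-positive eigenvalues of $Q_0$, and a lower bound for them, depend only on $Q_1$. This gives the bounds for $M'$.

For $0\le j\le2l-3$ let $S_j$ be the boundary of the cell
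$$\{\xi=0,\ r\le r_1,\ j\pi/l\le\phi\le(j+2)\pi/l\}$$
if $j$ is even, and of the corresponding cell in $\{\xi'=0\}$ if $j$ is odd. These are spheres of dimensions $n-4$ and $4$. By (\ref{apriori}) and Lemma \ref{sign} they miss $M'$, with the even ones on one side and the odd ones on the other. An even cell meets an odd sphere only on the axis, and transversally. Counting these points, we find that for $j$ even and $j'$ odd the linking number of $S_j$ and $S_{j'}$ is $\pm1$ if $|j-j'|=1$, and $0$ otherwise. This square matrix is triangular with units on the diagonal. So the $l-1$ even spheres are independent in $H_{n-4}(S^{n+1}\setminus M')$, which by Alexander duality is $H^4(M')$. \fin

\pt{D} {\it Proof of Theorem \ref{T3}.} Let $R_t$ be the rotation through the angle $t$ which mixes the factor $\mathbb C$ with a fixed plane of $\R^4$. For $0<|t|<1$ it takes the axis into $\{\xi\ne0,\ \xi'=0\}$, which misses $\Sigma$. So the axis of $\Sigma_j=R_{2^{-j}}\Sigma$ has positive distance from $\bigcup_{i\ne j}\Sigma_i$. Choose $s_j$ so that the tubes of radius $2s_j$ about these axes are disjoint, and the $j$th misses every $\Sigma_i$ with $i\neq j$.

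Apply Proposition \ref{block} to $\Sigma_j$, with $s=s_j$ and $l=j+1$, to get $M_j$ and $\omega_j$. We may take $\varepsilon$ so small at each step that $\omega=\sum\omega_j$ converges in $C^\infty$ and is as small as we like. The round metric multiplied by $e^{2\omega}$ then has positive Ricci curvature. Near $M_j$ we have $\omega=\omega_j$. So every $M_j$ is minimal in this one metric, with area and index at most $I$ and $b_4(M_j)\ge j$.

For $n\ge10$ take the product of the example for $n=8$ with the round $S^{n-8}$. Each eigenvalue of the second variation of $M_j\times S^{n-8}$ is the sum of one for $M_j$ and one for the Laplacian of the sphere. Those for $M_j$ are at least $-I$, so the index is again bounded. \fin

\section*{Appendix I \hskip 8pt The covering lemma}

Here we prove Lemma \ref{cover}. Call a ball stable if its intersection with $M$ is. Since $M$ is smooth, all sufficiently small balls are stable. Choose successively disjoint unstable balls of radius at most $r_*$, each with radius at most twice the infimum of those still available. The process stops after at most $k$ steps. Any unstable $D(x,r)$ with $r\le r_*$ then meets a chosen ball of radius at most $2r$.

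Let $S$ consist of the centres together with an $r_*/200$-net of $N$, moved very slightly so as to miss $M$. Put $d=\operatorname{dist}(\cdot,S)$. Then $\#S\le C(1+k)$, and for $x\in M$ we have $0<d(x)\le r_*/100$ and $D(x,d(x)/4)$ is stable.

On $M$ let $\chi_{j\alpha}=\psi(j+\log_2d)\phi_{j\alpha}$, where the mesh is $c2^{-j}$, so that supports have diameter at most $2^{-j-4}$. Discard those which vanish identically. Each set $\{\chi_{j\alpha}\ne0\}$ is stable, and
$$\sum\chi_{j\alpha}^2=1,\qquad\sum|\nabla\chi_{j\alpha}|^2\le Cd^{-2}.$$
Take maximal $2^{-j}$-separated subsets $S_j\subset S$, increasing with $j\in\mathbb Z$. Assign $\chi_{j\alpha}$ to a pair $(p,j)$, $p\in S_j$, such that its support lies in $D(p,2^{2-j})$. Each pair receives at most $C$ functions. Let $\Omega_{p,j}$ be the set where one of them is non-zero.

Call $(p,j)$ {\it isolated} if $S_{j+1}\cap D(p,2^{4-j})=\{p\}$. If it is not isolated, this ball contains a point of $S_{j+1}\setminus S_{j-4}$. A point of $S$ lies in this difference for at most five $j$, and each time is near at most $C$ points of $S_j$. So at most $C\#S$ pairs are not isolated. If $(p,j)$ is isolated, then $\Omega_{p,j}$ can meet $\Omega_{p',j'}$ only when $p'=p$ and $|j-j'|\le1$.

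For each $p$ go through each run of consecutive isolated pairs in order of increasing $j$, collecting the $\Omega_{p,j}$ as long as their union stays stable. When the next set would make it unstable, {\it mark} that pair and begin a new collection with the one after. Each marked pair completes an unstable union, which can meet only the preceding and following such unions. So at most $2k$ pairs are marked. Different collections cover disjoint sets.

Replace the functions of each collection by the square root of the sum of their squares. This does not increase $\sum|\nabla\chi|^2$. At most $C(1+k)$ of the original functions remain. Where they all vanish, every member of the new partition is $0$ or $1$, so that $\sum|\nabla\chi|^2=0$ almost everywhere there. For each remaining $\chi_{j\alpha}$ take a ball of radius $2^{-j}$ containing its support, and add a fixed cover of $N$ by unit balls. Then $\sum|\nabla\chi|^2\le CW$, and
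$$Q(f)=\sum Q(\chi f)-\int f^2\sum|\nabla\chi|^2\ge-C\int Wf^2 .$$
As $W\ge1$ and $\Ric$ is bounded, the lemma follows. \fin

\section*{Appendix II \hskip 8pt The barriers}

Here we prove Lemma \ref{bar}. For small $r$ the quantity $|\nabla\Psi|$ is comparable to $r^{5/2}$, and $|\nabla^2\Psi|\le Cr^{3/2}$. The function $r^{-3/2}\mathcal M(\Psi)$ is smooth in $(r,\cos2\theta)$ up to $r=0$. It vanishes where $\gamma=0$, because $\Sigma$ is minimal. So it equals $b\gamma$ with $b$ smooth, and for (i) it is enough to check that $b>0$ at $r=0$.

This is a computation in $\R^n$. On $S^{n-1}$ we have $|\nabla\gamma|^2=4\sin^22\theta$ and $\Delta\gamma=-2n\gamma-4c_0$. From
$$|\nabla\Psi|^2\mathcal M(\Psi)=|\nabla\Psi|^2\Delta\Psi-\tfrac12\langle\nabla|\nabla\Psi|^2,\nabla\Psi\rangle$$
we find
$$\big(\tfrac{49}4\gamma^2+4\sin^22\theta\big)\,b=(6n-47)\sin^22\theta+\tfrac{49}4\gamma\big(\tfrac{3n-7}2\gamma-4c_0\big).$$
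For $n=8$ we have $c_0=0$ and this is positive. For $n=9$ the last term is $\frac{49}4\gamma(10\gamma+\frac47)\ge-\frac1{10}$. It is positive unless $-\frac15\le\cos2\theta\le-\frac17$, and there the first term exceeds $6$. This proves (i).

For (ii) take the plus sign and $\phi_0=0$, the other cases being alike. Consider a point where $G=-t<0$, and put $\tau(\phi)=t+a\kappa^K\phi^K$, with $\kappa\le1$. At that point $\Psi=ar^K-\tau$, so $0<\tau\le Cr^{7/2}$. Since $|\tau'|\le Ka^{1/K}\tau^{1-1/K}$ and $K\ge4$,
$$|\nabla G-\nabla\Psi|\le C_Ka^{1/K}r^{5/2}.$$
So for small $a$ the gradient of $G$ is non-zero and nearly parallel to $\nabla\Psi$. By Young's inequality,
$$r|\tau'|+r^2|\tau''|\le C_K\kappa(\tau+ar^K).$$
Taking the trace of $\nabla^2\Psi$ on $(\nabla G)^\perp$ instead of $(\nabla\Psi)^\perp$ changes it by at most $C|\nabla G-\nabla\Psi|/r$. Let $\nabla^\top r$ be the projection of $\nabla r$ on $(\nabla G)^\perp$. Then (i) and $|\nabla^2r|\le C/r$ give
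$$r^2\mathcal M(G)\le-c\tau+\big(CK-K(K-1)|\nabla^\top r|^2\big)ar^K+C_K\kappa(\tau+ar^K).$$
Where $|\gamma|\le\frac12$ we have $|\nabla^\top r|\ge c$, with $c$ independent of $K$, once $a$ is small. Where $|\gamma|>\frac12$ we have $\tau\ge\frac12r^{7/2}$, which for small $a$ is much larger than $Kar^K$. So if we choose $K$ large, then $\kappa$ small, and then $a_0$ small, the right hand side is negative in both cases. \fin

\end{document}
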